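# Wilson's conjecture: locally nilpotent ω-categorical groups are nilpotent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Wilson's 1981 conjecture that every locally nilpotent ω-categorical group is nilpotent. This completes the classification of characteristically simple ω-categorical groups. It follows that every ω-categorical group is nilpotent-by-finite or interprets the atomless Boolean algebra. In particular, ω-categorical NIP groups are nilpotent-by-finite, as Krupiński conjectured. We also prove the analogue of Wilson's conjecture for Lie rings.

## 1. Introduction

A countable ω-categorical group has a finite characteristic series with characteristically simple factors. For a nonabelian finite simple group $S$, let $B(S)$ be the group of continuous functions from the Cantor set to $S$. Let $B^-(S)$ be the subgroup of functions that are trivial at a fixed point.

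**Fact 1** (Wilson [Wi], Apps [Ap]). *A countably infinite, characteristically simple, ω-categorical group is elementary abelian, or isomorphic to some $B(S)$ or $B^-(S)$, or a perfect $p$-group.*

Wilson conjectured that the last case does not occur, or equivalently that locally nilpotent ω-categorical groups are nilpotent. In [dET] this is called the main open question in the theory of ω-categorical groups.

### Previous results

Wilson [Wi] proved the conjecture for soluble groups, and Cherlin [Ch] proved its analogue for associative rings. Under model-theoretic hypotheses it was known for:

- groups without the strict order property (Macpherson [Ma]);
- NIP groups with finitely satisfiable generics (Krupiński [Kr]);
- generically stable groups (Dobrowolski–Krupiński [DK1, DK2]);
- groups of finite burden (Dobrowolski–Wagner [DW]);
- pseudofinite groups (Macpherson–Tent [MT]).

Without such hypotheses, d'Elbée [dE] proved it for 3-Engel groups and for 4-Engel groups of odd exponent. D'Elbée and Traustason [dET] proved it for $p$-groups whose 3-generated subgroups have class less than $p$. They also proved the Lie analogue for $n$-Engel Lie algebras of characteristic $p\ge n$.

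### New results

**Theorem A.** *Every locally nilpotent ω-categorical group is nilpotent. In particular, ω-categorical $p$-groups and ω-categorical Engel groups are nilpotent.*

**Theorem B.**

1. *A countably infinite, characteristically simple, ω-categorical group is elementary abelian or isomorphic to some $B(S)$ or $B^-(S)$.*
2. *Every ω-categorical group is nilpotent-by-finite or interprets, with parameters, an atomless Boolean algebra.*
3. *An ω-categorical group that is NIP, or more generally $\mathrm{NTP}_2$ or $n$-dependent for some $n$, is nilpotent-by-finite.*

The NIP case is Conjecture 0.2 of [Kr], and is the problem left open in the introduction of [DK1]. The $\mathrm{NTP}_2$ case answers the question in [DW, §8] on the virtual nilpotency of strong groups.

**Theorem C.** *Every locally nilpotent ω-categorical Lie ring is nilpotent. In particular, ω-categorical $n$-Engel Lie algebras are nilpotent, for every $n$ and every characteristic.*

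Theorem A uses one deep result, the quantitative solution of the restricted Burnside problem.

**Fact 2** (Vaughan-Lee–Zelmanov [VZ1]; see also [VZ2, GV]). *For every prime power $q$ there is an $h$ such that, for all $k\ge2$, every finite $k$-generator group of exponent dividing $q$ has order at most $k^{k^{\cdot^{\cdot^{k}}}}$, a tower of height $h$.*

Theorem B also uses Fact 1, which depends on the classification of finite simple groups, and the following result.

**Fact 3** (Archer–Macpherson [AM]). *A countable soluble ω-categorical group that is not nilpotent-by-finite interprets the countable atomless Boolean algebra.*

### Outline

Section 3 shows that an ω-categorical group generated by nilpotent normal subgroups is nilpotent. The main difficulty is to find any nontrivial nilpotent normal subgroup.

For this we pass to a relatively free group $F$ and choose a faithful module satisfying an identity $(g-1)^n=0$, with $n$ minimal. Minimality forces stabilizers of vectors to contain large subnormal subgroups of only logarithmic defect. Section 4 turns these into normal subgroups at a further logarithmic cost. Section 5 concludes that either $F$ has a nontrivial nilpotent normal subgroup, or its finitely generated subgroups grow too fast for Fact 2. Section 6 deduces Theorems A and B, and Section 7 treats Lie rings.

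Some of the ideas have antecedents. Coding a long chain by two elements, in Lemma 3.1, is modelled on Cherlin's work. The exchange identity there is in the spirit of the Razmyslov–Zubrilin method in PI theory. The first case of Lemma 4.2 resembles the usual arguments bounding the nonsoluble length of a finite group by its exponent. Section 7 is related to Kostrikin's thick sandwiches.

## 2. Conventions

All ω-categorical structures are taken countable, and finite structures count as ω-categorical. By the Ryll-Nardzewski theorem, $M$ is ω-categorical exactly when $\operatorname{Aut}(M)$ has finitely many orbits on each $M^k$. We use two standard consequences.

- **(O1)** The stabilizer of a finite tuple also has finitely many orbits on each $M^k$. So sections of a group or Lie ring that are invariant under this stabilizer are ω-categorical.
- **(O2)** The number of subsets of $M$ invariant under the stabilizer of a $k$-tuple is bounded in terms of $k$. In particular, $k$-generated substructures have bounded finite size.

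By (O2), an ω-categorical group has a finite unrefinable series of characteristic subgroups. Its factors are ω-categorical and characteristically simple. Finite Engel groups and Lie rings are nilpotent. So for ω-categorical groups and Lie rings, local nilpotency is equivalent to being $n$-Engel for some $n$.

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$, and commutators are left-normed. The subgroup generated by the $H$-conjugates of $K$ is $K^H$. A subgroup $K$ has *defect at most $d$* in $H$ if there is a chain $K=H_0\trianglelefteq\dots\trianglelefteq H_d=H$. This property passes to intermediate subgroups and to homomorphic images.

A *verbal operator* $\varphi$ assigns to each group its verbal subgroup for a fixed set of words. Verbal operators are monotone, commute with surjective homomorphisms, and are closed under composition. The lower central terms $\gamma_a$ are examples.

Modules are left modules, and $J_X$ is the augmentation ideal of $\mathbb ZX$. Recall that
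$$h-1\in J_X^a\qquad\text{for }h\in\gamma_a(X).\tag{2.1}$$
In particular, if a group acts faithfully on a module and trivially on the factors of a finite series of submodules, then it is nilpotent.

## 3. Groups generated by nilpotent normal subgroups

Let $V$ be an abelian group. We consider two situations:

- a group $U$ acts on $V$, and $X=\{g-1:g\in U\}\subseteq\operatorname{End}(V)$;
- an additive group $U$ acts biadditively on $V$, and $X$ is its image in $\operatorname{End}(V)$.

In either case, let $A$ be the unital ring generated by $X$.

**Lemma 3.1.** *Suppose that a group $\Gamma$ of automorphisms of the pair $(U,V)$ has finitely many orbits on $U$ and on $V^3$. If each $x\in X$ generates a nilpotent ideal of $A$, then $X$ generates a nilpotent ideal of $A$.*

*Proof.* Put $\mathfrak a(x)=AxA$ and $I_d=\sum_{x\in X}\mathfrak a(x)^d$. There are finitely many orbits on $U$, so $I_d=0$ for large $d$.

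Suppose that $I_1$ is not nilpotent, and take the largest $d$ for which $I_d$ is not nilpotent. Then $I_d$ acts non-nilpotently on some factor of the finite $\Gamma$-invariant series $(I_{d+1}^jV)_j$. Replacing $V$ by that factor, we may assume that $I_{d+1}=0$.

Call an expression $f(t)=a_0ta_1\cdots ta_d$, with $a_i\in A$, a *form*. We claim that for all forms $f,f'$, all $x,y\in X$ and all $a\in A$,
$$f(x)\,a\,f'(x)=0,\qquad f(x)\,a\,f'(y)=(-1)^df(y)\,a\,f'(x).\tag{3.1}$$

The first identity holds because $2d\ge d+1$. For the second, absorb $a$ into $f$. In the additive case put $z=x+y$ and $y^*=-y$. In the group case, with $x=g-1$ and $y=h-1$, put $z=gh-1$ and $y^*=h^{-1}-1$. Then $z\in X$, and
$$z\equiv y \bmod \mathfrak a(x),\quad x\equiv y^*\bmod\mathfrak a(z),\quad y^*\equiv-y\bmod\mathfrak a(y)^2,\quad z\equiv x\bmod\mathfrak a(y).$$
Using these congruences in turn, together with $I_{d+1}=0$, gives
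$$f(x)f'(y)=f(x)f'(z)=f(y^*)f'(z)=(-1)^df(y)f'(z)=(-1)^df(y)f'(x).$$
This proves (3.1).

Fix $m\ge2$. The values of forms on $X$ generate $I_d$ additively, so there is a nonzero element
$$f_1(u_1)f_2(u_2)\cdots f_{2m}(u_{2m})v_0\qquad(u_i\in X,\ v_0\in V).$$
Rename the arguments $x_1,\dots,x_m,y_1,\dots,y_m$. By (3.1), permuting arguments changes such a product only by a sign, and repeating an argument gives zero. Define
$$\alpha_i=f_2(x_i),\qquad\beta_j=f_1(y_j),\qquad v_{ij}=f_3(\cdot)\cdots f_{2m}(\cdot)v_0,\qquad w_j=\alpha_jv_{jj},$$
where $v_{ij}$ uses all the arguments except $x_i$ and $y_j$, in some order. For every $a\in A$, (3.1) gives:

- $\alpha_kv_{ij}=0$ for $k\ne i$, and $\alpha_iv_{ij}=\pm w_j$;
- $\beta_l\,a\,v_{ij}=0$ for $l\neq j$, and $\beta_j\,a\,v_{ij}=\pm\beta_l\,a\,v_{il}$ for all $l$;
- $\beta_jw_j\ne0$.

Put $v=\sum_{i=1}^mv_{ii}$ and $v'=\sum_{i=1}^{m-1}v_{i+1,i}$, and define
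$$W_0=0,\qquad W_{t+1}=\{av:a\in A,\ av'\in W_t\}.$$
This is an ascending chain of subgroups, each invariant under the stabilizer of $(v,v')$ in $\Gamma$.

We have $\alpha_tv=w_t$, $\alpha_1v'=0$, and $\alpha_tv'=\pm w_{t-1}$ for $t>1$. Hence $w_t\in W_t$ for $1\le t\le m$. On the other hand, for $j\geq 2$,
$$\beta_jav=\beta_jav_{jj}=\pm\beta_{j-1}av_{j,j-1}=\pm\beta_{j-1}av'.$$
By induction on $t$, it follows that $\beta_jW_t=0$ whenever $j>t$. Hence $w_t\notin W_{t-1}$.

So the triples $(v,v',w_t)$ lie in $m$ different $\Gamma$-orbits. Since $m$ was arbitrary, this is a contradiction. ∎

Call a Lie ring *characteristically simple* if no proper nonzero ideal is invariant under all its automorphisms. Part (b) below is known (see [Wi, dE]), and we include its short proof.

**Corollary 3.2.** *Let $G$ be an ω-categorical group.*

*(a) If $G$ is characteristically simple and has a nontrivial nilpotent normal subgroup, then $G$ is abelian.*

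*(b) If $G$ is soluble and locally nilpotent, then $G$ is nilpotent.*

*(c) If $G$ is generated by nilpotent normal subgroups, then $G$ is nilpotent.*

*Parts (a) and (b) also hold for Lie rings, with ideals in place of normal subgroups.*

*Proof.* (a) The nilpotent normal subgroups generate $G$. By Fitting's theorem, every element lies in one of them. Take a nontrivial element $b$ in the centre of such a subgroup. Then $V=\langle b\rangle^G$ is abelian.

Any $g\in G$ lies in a nilpotent normal subgroup containing $V$. So $g-1$ generates a nilpotent ideal in the ring generated by $G$ on $V$. Apply Lemma 3.1 with $\Gamma$ the stabilizer of $b$. It shows that $G$ acts nilpotently on $V$. Thus $Z(G)\ne1$, and so $Z(G)=G$.

(b) Let $V$ be a factor of an unrefinable characteristic series. It is abelian, and it suffices to show that it is central. Otherwise, let $U$ be the last nontrivial term of the derived series of $G/C_G(V)$. The operators $g-1$, for $g\in U$, commute and are nilpotent. Lemma 3.1 gives $[V,U]\ne V$. By unrefinability $[V,U]$ is trivial, contradicting the faithfulness of $U$.

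(c) Every finite subset of $G$ lies in a nilpotent normal subgroup, and this property passes to sections. By (a), $G$ is soluble. By (b), it is nilpotent.

For Lie rings, the proofs of (a) and (b) are the same, using the additive case of Lemma 3.1. One needs only that the centre of an ideal is an ideal, and that a sum of two nilpotent ideals is nilpotent. In (b) one uses an unrefinable series of ideals invariant under all automorphisms. ∎

## 4. From subnormal subgroups to normal subgroups

In this section $\mathcal W$ is a locally finite variety of groups of exponent dividing a prime power $q$. We write $F_r(\mathcal V)$ for the free group of rank $r$ in a variety $\mathcal V$.

For $\mathcal V\subseteq\mathcal W$, let $\mathcal V^-\subseteq \mathcal V$ be the variety generated by all groups $E/Z(E)$ such that
$$E\le B\in\mathcal V\quad\text{and}\quad[E,E^x]=1\text{ for some }x\in B.\tag{4.1}$$
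Put $\mathcal V_0=\mathcal W$ and $\mathcal V_{i+1}=\mathcal V_i^-$.

**Lemma 4.1.** *The variety $\mathcal V_e$ is trivial for some $e\geq1$.*

*Proof.* We first show that
$$|F_{2k}(\mathcal V^-)|\le|F_{k+1}(\mathcal V)|.\tag{4.2}$$
Configurations (4.1) are closed under Cartesian products. So $F_{2k}(\mathcal V^-)$ embeds in $E/Z(E)$ for one such configuration. Lift its generators to $a_1,\dots,a_k,b_1,\dots,b_k\in E$, and put $c_j=a_jb_j^{x^{-1}}$.

Both $E^x$ and $E^{x^{-1}}$ centralize $E$. The natural map $E\,C_B(E)\to E/Z(E)$ therefore sends $c_j$ to the image of $a_j$, and sends $c_j^x=a_j^xb_j$ to the image of $b_j$. So $F_{2k}(\mathcal V^-)$ is a section of $\langle c_1,\dots,c_k,x\rangle$, which proves (4.2).

By induction, $|F_{2^i+2}(\mathcal V_i)|\le|F_3(\mathcal W)|$ for all $i$. A nontrivial variety has $|F_r|\ge r$, so $\mathcal V_i$ is trivial for large $i$. ∎

Fix such an $e$. Let $v_i(X)$ be the least normal subgroup of $X$ with quotient in $\mathcal V_i$. For $1\le i\le e$ define the verbal operator
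$$\theta_i(X)=\bigl(v_i(X')\bigr)'\le X''.$$
For finite $X\in\mathcal W$, let $\ell_i(X)$ be the least $m$ with $\theta_i^m(X)=1$. Exponents on operators denote iteration.

**Lemma 4.2.** *Let $0\le i<e$ and $X\in\mathcal W$. Let $B\trianglelefteq X$ be abelian or belong to $\mathcal V_i$. If $K\le X$ has defect at most $2^m$ in $KB$, then*
$$\bigl(\theta_{i+1}^{qm}(K)\bigr)^B\le K.$$

*Proof.* Write $\theta=\theta_{i+1}$. The case $m=0$ is trivial.

*The case $m=1$.* Let $K\trianglelefteq N\trianglelefteq KB$, and fix $x\in B$. For nonempty $S\subseteq\mathbb Z/q\mathbb Z$ and $1\le j\le q$, put
$$K_S=\bigcap_{s\in S}K^{x^s}\trianglelefteq N,\qquad P_j=\prod_{|S|=j}K_S\trianglelefteq N\langle x\rangle.$$
We claim that $\theta(P_j)\le P_{j+1}$ for $j<q$.

Work in $N\langle x\rangle/P_{j+1}$. For $|S|=j$, let $E_S$ be the image of $K_S$. These groups commute pairwise, since $[K_S,K_{S'}]\le K_{S\cup S'}$. So it suffices to prove $\theta(E)=1$ for each $E=E_S$.

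Since $S+1\ne S$, we have $[E,E^x]=1$. Let $\bar B$ be the image of $B\cap N\langle x\rangle$. It is a normal subgroup containing the image of $x$. For $u,u'\in E$,
$$[u,u'^{-1}]=[u,u'^{-1}u'^x]=[u,[u',x]]\in\bar B.$$
Thus $E'\le\bar B$. If $B$ is abelian, then $\theta(E)\le E''=1$. If $B\in\mathcal V_i$, then $E'/Z(E')\in\mathcal V_{i+1}$ by (4.1). So $v_{i+1}(E')$ is abelian, and again $\theta(E)=1$.

The claim gives $\theta^q(K)\le\theta^q(P_1)\le P_q\le K^{x^{-1}}$. Since $x\in B$ was arbitrary, this case follows.

*The case $m>1$.* Take a chain $K=H_0\trianglelefteq\dots\trianglelefteq H_{2^m}=KB$, and put
$$M_t=\bigl(\theta^q(H_{2t})\bigr)^{H_{2t+2}}\qquad(0\le t<2^{m-1}).$$
By Dedekind's law, $H_{2t+2}=H_{2t}(B\cap H_{2t+2})$. The case $m=1$ therefore gives $M_t\le H_{2t}$. For consecutive indices we obtain
$$M_t\le\theta^q(H_{2t+2})\le M_{t+1}\le H_{2t+2},$$
so $M_t\trianglelefteq M_{t+1}$. The last $M_t$ is normal in $KB$.

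Thus $\theta^q(K)\le M_0\le K$, and $M_0$ has defect at most $2^{m-1}$ in $KB$, hence in $M_0B$. By induction,
$$\bigl(\theta^{qm}(K)\bigr)^B\le\bigl(\theta^{q(m-1)}(M_0)\bigr)^B\le M_0\le K.\qquad∎$$

The next proposition applies this lemma in stages. Its point is that the number of applications of $\theta_i$ is logarithmic in $\ell_i(H)$, the length measured by that same operator.

**Proposition 4.3.** *Let $H\in\mathcal W$ be finite, and let $K$ have defect at most $d\geq1$ in $H$. Let $m_1,\dots,m_e$ be natural numbers with $2^{m_i}\ge3\ell_i(H)$. Put*
$$\Theta=\theta_1^{qm_1}\circ\theta_2^{qm_2}\circ\dots\circ\theta_e^{qm_e}\circ\gamma_d.$$
*Then $\Theta(K)^H\le K$.*

*Proof.* We use the following observation.

$(*)$ *Let $H=B_0\ge\dots\ge B_L=1$ be normal subgroups of $H$. Suppose that $D\trianglelefteq Q\le H$ and $D^{B_t}\le QB_{t+1}$ for all $t<L$. Then some subgroup between $D$ and $Q$ has defect at most $L$ in $H$.*

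Indeed, put $D_0=H$ and $D_{t+1}=D^{D_t}$. Since $D^{QB_t}=D^{B_t}$, induction gives $D\le D_t\le QB_t$. So $D_L$ is as required.

For $1\le i\le e$, refine the series $(\theta_i^j(H))_j$ using
$$X\ge X'\ge v_i(X')\ge\theta_i(X).$$
This gives a series $\Sigma_i$ of normal subgroups of $H$, of length at most $2^{m_i}$, whose factors are abelian or in $\mathcal V_i$. Let $\Sigma_0$ be the series $H\ge1$, whose only factor is in $\mathcal V_0$.

We construct $K\ge K_e\ge\dots\ge K_0$ such that the defect of $K_i$ in $H$ is at most the length of $\Sigma_i$, and
$$K_e\ge\gamma_d(K),\qquad K_i\ge\theta_{i+1}^{qm_{i+1}}(K_{i+1})\quad(i<e).$$

Each factor $B=B_t/B_{t+1}$ of $\Sigma_e$ is abelian. Working modulo $B_{t+1}$, (2.1) and the bound on the defect give
$$[B,\gamma_d(K)]\le[B,\underbrace{K,\dots,K}_d]\le K.$$
So $(*)$, with $D=\gamma_d(K)$ and $Q=K$, provides $K_e$.

Suppose that $K_{i+1}$ has been constructed. Its defect is at most $2^{m_{i+1}}$. For each factor $B_t/B_{t+1}$ of $\Sigma_i$, apply Lemma 4.2 in $H/B_{t+1}$. This verifies the hypothesis of $(*)$ for $Q=K_{i+1}$ and $D=\theta_{i+1}^{qm_{i+1}}(K_{i+1})$, and so provides $K_i$.

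Finally, $K_0\trianglelefteq H$ and $\Theta(K)\le K_0\le K$. ∎

## 5. The main group-theoretic result

**Theorem 5.1.** *Let $G$ be a countable locally finite $p$-group of finite exponent. Assume that:*

- **(H1)** *every nontrivial normal subgroup of $G$ generates the same variety as $G$;*
- **(H2)** *there is $w\geq1$ such that, for every $g\in G$, each element of $\langle g\rangle^G$ is a product of at most $w$ conjugates of $g$.*

*Then $G$ is abelian.*

Throughout the proof, suppose that $G$ is not abelian. Let $q$ be its exponent and $\mathcal W$ the variety it generates. Let $F$ be free in $\mathcal W$ on $x_1,x_2,\dots$, and put $F_r=\langle x_1,\dots,x_r\rangle$. Let $\rho_r:F\to F_r$ be the retraction killing the other generators.

Homomorphisms to $G$ separate the elements of $F_r$. So $F_r$ is residually finite, and hence it is finite and obeys the bound of Fact 2. In particular, Section 4 applies to $\mathcal W$.

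By (H1), $G$ has no nontrivial abelian normal subgroup. Every homomorphism $F_r\to G$ extends to a surjection $F\to G$. Hence
$$F\text{ has no nontrivial abelian normal subgroup, and so no nontrivial nilpotent one.}\tag{5.1}$$

Let $c(r)$ be the nilpotency class of $F_r$, and put $\ell_i(r)=\ell_i(F_r)$. The functions $c,\ell_1,\dots,\ell_e$ are nondecreasing and bounded above by $|F_r|$.

They all tend to infinity. Indeed, $\mathcal V_1\ne\mathcal W$ by Lemma 4.1. So (H1) shows that $N'\ne1$ and $v_i(N)\ne1$ whenever $1\ne N\trianglelefteq G$ and $i\ge1$. Hence no $\gamma_d(G)$ and no $\theta_i^m(G)$ is trivial.

### Step 1. A minimal faithful module

Call a $\mathbb ZF$-module $M$ *$n$-admissible* if:

1. $(g-1)^nM=0$ for every $g\in F$;
2. $J_X^{c(r+1)}M=0$ for every $r\ge1$ and every $r$-generated subgroup $X\le F$.

This property passes to sections and direct sums.

There is a faithful $c(2)$-admissible module. To see this, let $A_s$ be a maximal abelian normal subgroup of the finite $p$-group $F_s$, so that $C_{F_s}(A_s)=A_s$. Let $F$ act on $A_s$ by conjugation through $\rho_s$. If $X$ is $r$-generated and $a\in A_s$, then $\langle\rho_s(X),a\rangle$ has class at most $c(r+1)$. So $A_s$ is $c(2)$-admissible. The kernel of the action on $\bigoplus_sA_s$ meets each $F_s$ inside $A_s$. It is therefore abelian, and trivial by (5.1).

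Choose a faithful $n$-admissible module $V$ with $n$ minimal. Then $n\ge2$. Let $R\trianglelefteq F$ consist of the elements that act trivially on every $(n-1)$-admissible module. We have
$$R\ne1,$$
since otherwise a direct sum of such modules would be faithful. Put $D_s=R\cap F_s\trianglelefteq F_s$.

### Step 2. Halving the length of an action

**Lemma 5.2.** *Let $M$ be $n$-admissible, and let $v\in M$ be fixed by $Y=F_s$. Let $N\le F$ be normalized by $Y$, and put $N^*=[N,D_s,D_s,D_s]$. If $J_N^{2l}v=0$, then $J_{N^*}^{\,l}v=0$.*

*Proof.* For $t\ge0$, let $M_t$ be the additive span of the elements
$$(h_1-1)\cdots(h_r-1)v\quad\text{with}\quad r\ge0,\quad h_j\in\gamma_{a_j}(N),\quad\sum_j(2a_j-1)\ge t.$$
This is a descending filtration of $\mathbb ZN\cdot v$ by $NY$-submodules. The weight condition implies $\sum a_j\ge t/2$, so $M_{4l}=0$ by (2.1).

Put $\bar M=\bigoplus_tM_t/M_{t+1}$, and let $\bar v\in M_0/M_1$ be the class of $v$. The group $N$ acts trivially on $\bar M$. We show that $D_s$ does too.

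For $h\in\gamma_a(N)$, the element $h-1$ induces an operator $\xi_{h,a}$ of degree $2a-1$ on $\bar M$. These operators generate $\bar M$ from $\bar v$. They also commute. Indeed, if $h'\in\gamma_{a'}(N)$, then
$$(h-1)(h'-1)-(h'-1)(h-1)=h'h\,([h,h']-1),$$
and this raises the filtration by at least $2(a+a')-1$, which exceeds $(2a-1)+(2a'-1)$.

Let $T_a\le M_{2a-1}/M_{2a}$ be the span of the elements $\xi_{h,a}\bar v$, for $h\in\gamma_a(N)$. It is a $Y$-submodule. For $y\in Y$ we have $(hy-1)v=(h-1)v$, and $hy$ acts on $\bar M$ as $y$ does. So the equation $(hy-1)^nv=0$ gives
$$(y-1)^{n-1}\xi_{h,a}\bar v=0.$$
As a section of the $Y$-module $M$, the module $T_a$ also satisfies condition 2 for subgroups of $Y$. Viewed as an $F$-module through $\rho_s$, it is therefore $(n-1)$-admissible. Hence $D_s$ acts trivially on $T_a$.

Now let $z\in D_s$. The operators $\xi_{h,a}$ and $z\xi_{h,a}z^{-1}=\xi_{zhz^{-1},a}$ agree on $\bar v$. Both belong to a commuting family that generates $\bar M$ from $\bar v$, so they agree everywhere. Thus $z$ commutes with every $\xi_{h,a}$ and fixes $\bar v$. It follows that $z$ acts trivially on $\bar M$.

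So $ND_s$ acts trivially on every $M_t/M_{t+1}$. Since $N^*\le\gamma_4(ND_s)$, (2.1) gives $J_{N^*}^{\,l}v\subseteq M_{4l}=0$. ∎

### Step 3. A verbal subgroup that must vanish

For $s\ge1$ define
$$d(s)=3\lceil\log_2c(s+2)\rceil,\qquad m_i(s)=\lceil\log_2(3\ell_i(s+1))\rceil,$$
$$\Theta_s=\theta_1^{qm_1(s)}\circ\dots\circ\theta_e^{qm_e(s)}\circ\gamma_{d(s)}.$$

**Lemma 5.3.** *For every $s\geq1$ we have $\Theta_s(D_s)=1$.*

*Proof.* Let $M$ be $n$-admissible, let $v\in M$ be fixed by $F_s$, and let $x\in F$. We first show that $\Theta_s(D_s)$ fixes $xv$.

The group $H=\langle F_s,x\rangle$ is $(s+1)$-generated. Hence $J_H^{c(s+2)}v=0$ and $\ell_i(H)\le\ell_i(s+1)$. Put $N_0=H$ and $N_{j+1}=[N_j,D_s]$. These subgroups are all normalized by $F_s$. Applying Lemma 5.2 a total of $\lceil\log_2c(s+2)\rceil$ times shows that $N_{d(s)}$ fixes $v$.

The subgroup $D_sN_{j+1}$ is the normal closure of $D_s$ in $D_sN_j$. So $K=D_sN_{d(s)}$ has defect at most $d(s)$ in $H$, and it fixes $v$. By Proposition 4.3,
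$$\Theta_s(D_s)^H\le\Theta_s(K)^H\le K.$$
Hence $\Theta_s(D_s)$ fixes $xv$.

Now return to the faithful module $V$. Let $V_j$ be the $F$-submodule generated by $\{v\in V:J_{F_s}^jv=0\}$. Then $V_0=0$ and $V_{c(s+1)}=V$. Each factor $V_{j+1}/V_j$ is $n$-admissible and is generated, as an $F$-module, by $F_s$-fixed vectors.

By the first part, $\Theta_s(D_s)$ acts trivially on every factor. So does its normal closure in $F$. Since $V$ is faithful, that normal closure is nilpotent. It is trivial by (5.1). ∎

### Step 4. A condition under which it does not vanish

Fix $r$ with $D_r\ne1$.

**Lemma 5.4.** *Let $k\ge1$ and $s=r+(e+1)wk$. If $\varphi_0,\dots,\varphi_e$ are verbal operators with $\varphi_j(F_k)\ne1$ for all $j$, then*
$$(\varphi_e\circ\dots\circ\varphi_0)(D_s)\ne1.$$

*Proof.* Suppose that $1\ne z\in F_u$ and that $\varphi$ is a verbal operator with $\varphi(F_k)\ne1$. We claim that
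$$\varphi\bigl(\langle z\rangle^{F_{u+wk}}\bigr)\ne1.\tag{5.2}$$

Choose $\pi:F_u\to G$ with $g=\pi(z)\ne1$. By (H1), $\langle g\rangle^G$ contains a $k$-generated subgroup $P$ with $\varphi(P)\ne1$. By (H2), its generators are products of conjugates of $g$, using at most $wk$ conjugating elements in all. Extend $\pi$ to $F_{u+wk}$ by sending the new generators to those elements. The image of $\langle z\rangle^{F_{u+wk}}$ then contains $P$. This proves (5.2).

Put $Q_0=D_s$ and $Q_{j+1}=\varphi_j(Q_j)$. These subgroups are normal in $F_s$. By (5.2) and induction, $Q_j\cap F_{r+jwk}\ne1$ for $0\le j\le e+1$. ∎

### Step 5. The contradiction

Let $s=r+(e+1)wk$. The operator $\Theta_s$ is a composite of the $e+1$ operators $\gamma_{d(s)}$ and $\theta_i^{qm_i(s)}$. By Lemmas 5.3 and 5.4, one of them vanishes on $F_k$. That is,
$$c(k)<d(s)\qquad\text{or}\qquad\ell_i(k)\le qm_i(s)\ \text{ for some }i.$$

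Put $C=(e+1)w+1$. For large $k$ we have $s+2\le Ck$. So there is a constant $C_1>0$ such that, for every large $k$, some $f\in\{c,\ell_1,\dots,\ell_e\}$ satisfies
$$f(Ck)\ge2^{f(k)/C_1}.\tag{5.3}$$

Let $\log^*x$ be the number of applications of $\log_2$ needed to bring $x$ down to at most 1. Consider $k=C^j$ for $0\le j<J$. By the pigeonhole principle, a single function $f$, depending on $J$, satisfies (5.3) for at least $J/(e+1)-O(1)$ of these values.

Each of our functions is nondecreasing and tends to infinity. Moreover, the second iterate of $x\mapsto2^{x/C_1}$ exceeds $2^x$ for large $x$. Therefore
$$\log^*|F_{C^J}|\ \ge\ \log^*f(C^J)\ \ge\ \frac{J}{2(e+1)}-O(1).$$
But Fact 2 gives
$$\log^*|F_{C^J}|\le\log^*(C^J)+O(1)=o(J).$$
This contradiction proves Theorem 5.1. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** By Corollary 3.2(b), it suffices to show that a nontrivial, characteristically simple, locally nilpotent ω-categorical group $G$ is abelian. Such a group is locally finite of finite exponent, and is the direct product of its Sylow subgroups. So it is a $p$-group.

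For $z\ne1$, put
$$G_0(z)=G,\qquad G_{i+1}(z)=\langle z\rangle^{G_i(z)}.$$
These subgroups are invariant under the stabilizer of $z$ in $\operatorname{Aut}(G)$. By (O1) they are ω-categorical, and by (O2) the sequence stabilizes. Its final term $S(z)$ is the smallest subnormal subgroup of $G$ containing $z$.

There are finitely many orbits of elements, so the groups $S(z)$ generate only finitely many different varieties. Choose $z\neq 1$ for which this variety is minimal under inclusion.

If $1\ne N\trianglelefteq S(z)$ and $1\ne z'\in N$, then $N$ is subnormal in $G$, so $S(z')\le N$. By minimality, $N$ generates the same variety as $S(z)$. Thus $S(z)$ satisfies (H1).

It also satisfies (H2). For $g\in S(z)$, the sets of products of at most $j$ conjugates of $g$ in $S(z)$ form an ascending chain invariant under the stabilizer of $g$. Once two consecutive terms agree, the chain is constant. By (O2) this happens after boundedly many steps.

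By Theorem 5.1, $S(z)$ is abelian. We now show by downward induction that $G_i(z)$ is nilpotent for every $i\ge1$. If $G_{i+1}(z)$ is nilpotent, then its conjugates under $G_{i-1}(z)$ are nilpotent normal subgroups of $G_i(z)$, and they generate $G_i(z)$. So $G_i(z)$ is nilpotent by Corollary 3.2(c).

In particular, $G_1(z)$ is a nontrivial nilpotent normal subgroup of $G$. By Corollary 3.2(a), $G$ is abelian. ∎

**Proof of Theorem B.** Part 1 follows from Fact 1 and Theorem A.

For part 2, take an unrefinable characteristic series of the group. Suppose that some factor $Q$ is $B(S)$ or $B^-(S)$. The normal closure of $f\in Q$ consists of all the continuous functions supported in the clopen set $\operatorname{supp}f$. So the relation $\operatorname{supp}g\subseteq\operatorname{supp}f$ is invariant under $\operatorname{Aut}(Q)$, and hence definable. Fixing $f\ne1$, we interpret the atomless Boolean algebra of clopen subsets of $\operatorname{supp}f$.

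Otherwise every factor is finite or abelian, by part 1. The intersection of the centralizers of the finite factors is then a soluble characteristic subgroup of finite index. Apply Fact 3 to it.

For part 3, the stated properties are preserved under interpretation with parameters. So it suffices to see that the atomless Boolean algebra has none of them. Choose an array $(a_{ij})_{i,j<\omega}$ in it whose rows consist of pairwise disjoint elements, and in which any finitely many entries from distinct rows have nonzero meet. On this array, the formula $0\ne x\le y$ witnesses $\mathrm{TP}_2$. The formula $x\wedge y_1\wedge\dots\wedge y_n\ne0$ witnesses the $n$-independence property. ∎

## 7. Lie rings

The proof of Theorem C also uses a minimal faithful module, but it needs no growth estimate.

**Proof of Theorem C.** Take a longest chain of subrings invariant under all automorphisms, each an ideal in the next. Its factors are ω-categorical and characteristically simple. By Corollary 3.2(b), it suffices to show that they are abelian.

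So suppose that $L$ is ω-categorical, locally nilpotent, characteristically simple and nonabelian. Then $Z(L)=0$ and $[L,L]=L$. Let $c(r)$ bound the class of its $r$-generated subrings. By (O2), there is $k$ such that the ideal generated by any $y\in L$ is additively spanned by the elements
$$[y,u_1,\dots,u_j]\qquad(0\le j\le k,\ u_i\in L).\tag{7.1}$$
We will find a nonzero nilpotent ideal, contradicting Corollary 3.2(a).

Let $F$ be free on $x_1,x_2,\dots$ in the variety generated by $L$, and put $F_s=\langle x_1,\dots,x_s\rangle$. Fix a surjection $\pi:F\to L$. Call an $F$-module *$n$-admissible* if:

1. $\sum_{\sigma\in \mathrm{Sym}(n)}u_{\sigma(1)}\cdots u_{\sigma(n)}$ acts as zero for all $u_1,\dots,u_n\in F$;
2. every product of $c(r+1)$ operators from an $r$-generated subring acts as zero.

Take the direct sum of the adjoint module $L$ over all homomorphisms $F\to L$. It is faithful because $Z(L)=0$. It is $c(2)$-admissible, condition 1 being the linearized Engel identity.

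Choose a faithful $n$-admissible module $V$ with $n$ minimal, so $n\geq2$. Let $R\ne0$ be the intersection of the kernels of all $(n-1)$-admissible modules.

Admissibility is preserved by pulling back along endomorphisms of $F$, so $R$ is a fully invariant ideal. Every homomorphism $F\to L$ is $\pi$ composed with an endomorphism of $F$. Hence $\pi(R)$ is a nonzero ideal invariant under $\operatorname{Aut}(L)$, and so $\pi(R)=L$. Since $L$ is perfect, there are $z_0,\dots,z_k\in R$ such that
$$y=[z_0,\dots,z_k]\quad\text{satisfies}\quad\pi(y)\ne0.$$

Choose $Y=F_s$ containing all the $z_j$, and put $\nu=c(s+1)$. Let $T_i\le V$ consist of the vectors killed by all products of $i$ elements of $Y$. Thus $T_0=0$, $T_\nu=V$ and $YT_i\subseteq T_{i-1}$. Write $F^jT_i$ for the additive span of the elements $u_1\cdots u_jt$, with $u_a\in F$ and $t\in T_i$. Each $FT_i$ is a $Y$-submodule.

Apply condition 1 to $y_1,\dots,y_{n-1}\in Y$ and $u\in F$, acting on $t\in T_i$. Every term in which $u$ is not rightmost lies in $FT_{i-1}$. The remaining terms show that $FT_i/FT_{i-1}$ is $(n-1)$-admissible, when viewed as an $F$-module through the retraction $F\to Y$. So for $z\in R\cap Y$ we have $zFT_i\subseteq FT_{i-1}$, and hence
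$$[z,u]\,T_i\subseteq FT_{i-1}\qquad(u\in F).\tag{7.2}$$

Put $V_m=\sum_{i+j\le m}F^jT_i$. Then $V_m=0$ for $m\le0$, $V_\nu=V$, and $FV_m\subseteq V_{m+1}$. We claim that $zV_m\subseteq V_{m-1}$ for $z\in R\cap Y$. For $t\in T_i$,
$$z\,u_1\cdots u_jt=u_1\cdots u_j\,zt+\sum_{a=1}^ju_1\cdots[z,u_a]\cdots u_jt.$$
The first term lies in $F^jT_{i-1}$. In each other term, moving $[z,u_a]$ to the right end changes the term by an element of $F^{j-1}T_i$. After this move it lies in $F^jT_{i-1}$, by (7.2). This proves the claim.

It follows that $yV_m\subseteq V_{m-k-1}$. So every element $[y,u_1,\dots,u_j]$ with $j\le k$ and $u_a\in F$ maps $V_m$ into $V_{m-1}$. Any Lie product of $\nu$ such elements kills $V$, and is therefore zero in $F$.

Applying $\pi$ and using (7.1), we see that $\pi(y)$ generates a nonzero nilpotent ideal of $L$. This is the required contradiction. ∎
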